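# On proper mappings between semialgebraic domains and separation of variables for holomorphic correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a proper holomorphic mapping between arbitrary bounded semialgebraic domains is, in suitable algebraic coordinates, a product of functions of one variable. It is algebraic if the boundary has no Levi-flat piece. The transcendental factors are classified, and a reflection principle requiring no boundary regularity is established.

## 1. Introduction

Webster [W] proved that a local biholomorphism between Levi-nondegenerate real algebraic hypersurfaces in $\mathbb C^n$, $n>1$, is algebraic. This was carried to higher codimension by Sharipov and Sukhov [SS], to different dimensions by Huang [H], and to degenerate manifolds in [BR], [BER], [Z3]. These theorems start from a mapping that is already differentiable on the manifold. For proper mappings of bounded domains with smooth algebraic boundary the necessary regularity is known [DF2]; see also [S], [E].

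A domain given by several polynomial inequalities has corners, cusps and degenerate faces. Its mappings need not be algebraic, as the Riemann mapping of a square shows. The results known to us assume additional structure. Remmert and Stein [RS] treat polyhedra. Zaitsev treats automorphisms that extend to the boundary [Z1], and domains of polyhedral type with many characteristic foliations in general position [Z2]. The preprint [O] treats domains with a compact quotient.

Here we consider all bounded semialgebraic domains. We show that the variables of every proper mapping separate (Theorem 1). Transcendence has only two sources: conformal mappings of one variable, and exponential or elliptic functions on linear polyhedra (Theorem 2). The main tool is a reflection principle with no smoothness or convexity hypothesis (Theorem 3). It rests on an integral estimate which prevents a face from being mapped into a corner, and on an induction over algebraic slices. As in [SS], we recover a mapping from its restrictions to families of algebraic subvarieties.

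Section 2 contains the definitions and statements. In sections 3 and 4 we derive Theorem 1 and its corollaries from Theorem 3, and in section 5 we deduce Theorem 2. Theorem 3 is proved in sections 6 and 7.

## 2. The results

Let $V\subset\mathbb C^N$ be an irreducible algebraic variety of dimension $n\ge1$, and let $\Omega\subset\mathbb C^N$ be a bounded open semialgebraic set. An irreducible component $D$ of the analytic set $V\cap\Omega$ is called a *bounded semialgebraic domain* of dimension $n$. The main case is $V=\mathbb C^n$, where $D$ is any connected bounded open set described by finitely many real polynomial equations and inequalities. We admit singular $V$ because the proof proceeds by slicing. Primes refer to a second domain $D'\subset V'\subset\mathbb C^{N'}$ of the same dimension.

A *Nash* function or chart is one that is holomorphic and algebraic. Its *degree* is the degree of the Zariski closure of its graph.

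The set $\partial D=\overline D\setminus D$ is compact and semialgebraic, of real dimension at most $2n-1$. Fix a closed semialgebraic set $\Sigma\subset\partial D$ of dimension at most $2n-2$ with the following property: near each point of $\partial D\setminus\Sigma$, the variety $V$ is smooth and $\partial D$ is a real-analytic hypersurface with Levi form of constant rank. The set $\partial D\setminus\Sigma$ is not empty, since a set of real codimension two cannot disconnect $V_{\rm reg}$.

**Definition 1.** A *face* of $D$ is a small connected piece $H=\partial D\cap U=\{\rho=0\}$ of $\partial D\setminus\Sigma$, together with a side $U^+=\{\rho<0\}$ contained in $D$. Here $U$ is a Nash chart, $\rho$ is real-analytic and algebraic, and $d\rho\ne0$. If $D$ lies on both sides, we count two faces. For $n=1$ every face is regarded as both Levi-flat and strictly pseudoconvex.

**Definition 2.** A *proper correspondence* is an irreducible closed analytic set $\Gamma\subset D\times D'$ of dimension $n$ whose projections to $D$ and $D'$ are proper. A *branch* of $\Gamma$ is a local holomorphic mapping whose graph lies in $\Gamma$.

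The graph of a proper holomorphic mapping $D\to D'$ is the basic example.

**Definition 3.** A face $H$ of $D$ is *matched* by $F$ if $F:U\to U'$ is a biholomorphism that takes $H$ to a face $H'$ of $D'$, and $F|_{U^+}$ is a branch of $\Gamma$.

This notion is symmetric in $D$ and $D'$. Our main result is the following.

**Theorem 1.** *Let $\Gamma$ be a proper correspondence between bounded semialgebraic domains $D$ and $D'$ of dimension $n$.*

*(a) Near a generic point, a branch of $\Gamma$ has in suitable Nash charts $x$, $x'$ the form*
$$x_1'=g_1(x_1),\ \dots,\ x_n'=g_n(x_n),\tag{2.1}$$
*where each $g_i$ is either the identity or transcendental. If $g_i$ is transcendental, then some analytic continuation of $x_i$ is constant on the complex leaves of a Levi-flat face of $D$.*

*(b) Every face of $D$ or of $D'$ contains a matched face.*

For a proper mapping, (b) says that it extends holomorphically across a dense open subset of every face. In particular, the faces of $D$ and $D'$ have the same local $CR$ types at generic points.

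**Corollary 1.** *Let $D,D'\subset\mathbb C^n$ be bounded semialgebraic domains, and let $D$ have no Levi-flat face. Then every proper holomorphic mapping $D\to D'$ is algebraic. Its degree is bounded in terms of $n$ and the degrees of real algebraic hypersurfaces containing $\partial D$ and $\partial D'$. Every proper holomorphic mapping $D\to D$ is an automorphism.*

The last assertion extends Alexander's theorem for the ball [A].

**Corollary 2.** *Let $\{D_a\}$ be a semialgebraic family of bounded domains in $\mathbb C^n$ without Levi-flat faces. Then the set of pairs $(a,b)$ such that $D_a$ is biholomorphic to $D_b$ is semialgebraic.*

The second theorem describes the transcendental factors and the domains that can carry them.

**Theorem 2.** *The charts in (2.1) can be chosen, and the indices divided into blocks $I_0,I_1,\dots,I_s$ (where $I_0$ may be empty), so that the following hold.*

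1. *$g_i$ is the identity for $i\in I_0$ and is transcendental otherwise.*
2. *If $j\ge1$ and $I_j$ has at least two elements, then there are local parameters $t_i$ such that $x_i=E(t_i)$ and $x_i'=E'(t_i)$ for $i\in I_j$. The functions $E,E'$ depend only on the block, and each has the form $t$, $e^{ct}$ or $\wp_\Lambda(t)$.*
3. *Near a generic point of any face of $D$, for a suitable continuation of the chart $x$, the face is given by an equation in the variables of a single block. For a block as in (2), this equation is $\operatorname{Re}\sum c_it_i=\mathrm{const}$.*

Both kinds of transcendental block occur. The Riemann mapping of a square, multiplied by the identity of a ball, gives a block with one index. The mapping $(e^{t_1},e^{t_2})$ takes the polyhedron
$$\{|\operatorname{Re}t_j|<1,\ |\operatorname{Im}t_j|<1,\ \operatorname{Re}(t_1+t_2)<1\}$$
biholomorphically onto a semialgebraic domain, and gives a block with two indices.

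The chart $x$ may be multivalued on $D$, and we do not claim that $D$ is a product. For the mapping from the symmetric square of a square to that of a disc, $x_1$ and $x_2$ are the roots of a quadratic equation. Boundedness cannot be dropped, as the automorphisms of $\mathbb C^n$ show.

Both theorems depend on the following reflection principle.

**Theorem 3.** *Every proper correspondence between bounded semialgebraic domains has a matched face. If $n=1$, every face contains a matched face.*

## 3. Faces and algebraic slices

Both projections of $\Gamma$ are finite and surjective. Remove from $D$ the singular points of $V$ and the branch locus of $\Gamma\to D$. Over the remaining set $D^\circ$, the set $\Gamma$ is a connected covering of some degree $\mu$, so all branches are continuations of one another. Nash functions continue along every path that avoids a certain proper algebraic subset. We perturb paths to avoid such subsets without further comment.

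Let $H$ be a face. For $z\in U^+$ denote the points of $\Gamma$ over $z$ by $w_1(z),\dots,w_\mu(z)$. By properness they approach $\partial D'$ as $z$ approaches $H$. Choose a linear function $\ell$ that separates the points of a generic fibre. Put $T_\nu=\ell(w_\nu)$ and $P(z,T)=\prod(T-T_\nu)$, and let $\Delta\not\equiv0$ be the discriminant of $P$. Lagrange interpolation gives
$$P(z,T_\nu)=0,\qquad \Delta(z)\,w_\nu=R(z,T_\nu),\tag{3.1}$$
where $P$ and $R$ are polynomials in $T$ with bounded holomorphic coefficients on $U^+$. Differentiating (3.1), we obtain the following fact.

$(*)$ *Each derivative of $w_\nu$, multiplied by a suitable power of $\Delta$, is a polynomial in $T_\nu$, in the coefficients of $P$ and $R$, and in their derivatives in the same variables.*

**Lemma 3.1.** *Suppose that $F$ is holomorphic near a point of a face $H$ and that its graph over $U^+$ lies in $\Gamma$. Then $H$ contains a face matched by $F$.*

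*Proof.* The mapping $F$ takes values in $V'$ and has discrete fibres in $U^+$. Hence it is a local biholomorphism into $V'_{\rm reg}$ outside a proper analytic subset, and such a subset cannot contain $H$. By properness $F(H)\subset\partial D'$. This image has dimension $2n-1$, so it is not contained in $\Sigma'$. ∎

**Lemma 3.2.** *Let $H$ be a face, and let $(c,v)\in\mathbb C^{n-m}\times\mathbb C^m$ be holomorphic coordinates on $U$ whose slices $U_c=\{c=\mathrm{const}\}$ are transversal to $H$. Suppose that for each $c$ in a non-meagre set we have a holomorphic mapping $f_c$, defined on a neighbourhood in $U_c$ of some point of $H$. Suppose that this neighbourhood meets $U^+\cap D^\circ$, and that the graph of $f_c$ over $U^+$ lies in $\Gamma$.*

*Then $H$ contains a matched face. On some slice through this face the matching map coincides with $f_c$.*

*Proof.* For each such $c$ choose balls $B\ni c$ and $Y^*\subset Y\subset\mathbb C^m$ with rational centres and radii, and integers $M,\nu$, such that:

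- $B\times Y\subset U$, and $\{c\}\times Y$ meets $H$;
- $f_c$ is defined on $Y$ and $|f_c|\le M$ there;
- $B\times Y^*\subset U^+\cap D^\circ$, and $f_c=w_\nu(c,\cdot)$ on $Y^*$.

To arrange this we may first move to another point of $H$ on the slice. There are only countably many choices. So one of them serves for all $c$ in a set $C$ that is dense in a ball $B_1\subset B$.

By Montel's theorem, $w_\nu(c,\cdot)$ extends to $Y$ with the bound $M$ for every $c\in B_1$, and the extension $F(c,v)$ is continuous. It is holomorphic in $c$ for $v\in Y^*$. By Morera's theorem and the identity theorem in $v$, it is holomorphic on $B_1\times Y$. Since $C$ is dense and $\Gamma$ is closed in $D\times\mathbb C^{N'}$, the graph of $F$ over $U^+$ lies in $\Gamma$. Now apply Lemma 3.1. The resulting face meets slices with $c\in C$. ∎

Let $f$ be a branch on $U_0\subset D^\circ$, and let $u:U_0\to\mathbb C^{n-m}$, $0<m<n$, be a Nash submersion with connected fibres. Call $u$ *admissible* if $f$ maps each fibre of $u$ into an algebraic variety of dimension $m$.

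For an admissible $u$, let $V_c$ and $V'_c$ be the Zariski closures of $u^{-1}(c)$ and of its image. Let $\Gamma_c$ be the irreducible component of $\Gamma\cap(V_c\times\mathbb C^{N'})$ containing the graph of $f$ over $u^{-1}(c)$. It has dimension $m$, and it lies in $V_c\times V_c'$ because an open piece of it does. By Remmert's theorem its projections $D_c$ and $D_c'$ are irreducible components of $V_c\cap\Omega$ and $V_c'\cap\Omega'$. Thus the *slice* $\Gamma_c$ is a proper correspondence between bounded semialgebraic domains of dimension $m$, and $\partial D_c\subset\partial D$.

**Lemma 3.3.** *Suppose that Theorem 3 holds in dimension $m$, and let $u$ be admissible. Then $f$ and $u$ can be continued along a common path to a face $H$, so that $f$ matches $H$ and $u$ is a Nash submersion near $H$ with fibres transversal to $H$.*

*Proof.* Let $\widetilde V\subset\mathbb C^{n-m}\times V$ be the Zariski closure of the graph of $u$. It contains $\{c\}\times V_c$. Call a point $(c,p)\in\widetilde V$ with $p\in\partial D$ *good* if:

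- $p\notin\Sigma$;
- near $(c,p)$ the set $\widetilde V$ is the graph of a Nash mapping $u_1$ over a neighbourhood of $p$ in $V$;
- $u_1|_{\partial D}$ is a submersion at $p$.

The points that violate one of the first two conditions form a semialgebraic set of real dimension at most $2n-2$. Combining this with Sard's theorem, we see that for $c$ in a dense open set the points over $c$ that are not good form a set of dimension at most $2m-2$.

For such $c$, Theorem 3 gives a face $H_c$ of $D_c$ matched by a mapping $f_c$. Since $\dim H_c=2m-1$, it contains a point $p$ with $(c,p)$ good. Near $p$ we have $V_c=u_1^{-1}(c)$ and $H_c=\partial D\cap V_c$, and the side of $H_c$ lies in the side of a face of $D$.

Shrink $U_0$ so that it misses the branch locus of $\widetilde V\to V$. Let $\Gamma_c^\circ$ be the part of $\Gamma_c$ that lies over $D^\circ$ and off this locus. It is connected and dense in $\Gamma_c$, because $\Gamma_c$ is irreducible.

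Countably many faces with mappings $u_1$ account for all good points, so Lemma 3.2 applies to one of them. It gives a matching map $F$ that coincides with some $f_c$ on a slice. A path in $\Gamma_c^\circ$, together with the constant $c$, continues $(f,u)$ into $(F,u_1)$. ∎

## 4. Segre varieties and separation of variables

The next lemma is essentially known [W], [BR], [BER]. We include the argument because we need the bound on the degree.

**Lemma 4.1.** *Let a biholomorphism $f$ take a real algebraic hypersurface $H$ to a real algebraic hypersurface $H'$. Near a generic point of $H$ there are Nash submersions $\pi,\pi'$ to some $\mathbb C^m$, and a local biholomorphism $g$, such that*
$$\pi'\circ f=g\circ\pi$$
*and $H$, $H'$ are unions of fibres of $\pi$, $\pi'$. Either $m=1$ and $H$ is Levi-flat, or $m\ge2$ and $g$ is Nash. In the second case the degrees of $\pi,\pi',g$ are bounded in terms of $n$ and the degrees of the defining functions.*

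*Proof.* Complexify the equation of $H$ as $\rho(z,\eta)=0$ and solve it as $\eta_n=\Theta(\eta_*,z)$, where $\eta_*=(\eta_1,\dots,\eta_{n-1})$. For fixed $z$ this is the Segre variety $Q_z$, written in the conjugate variables.

Let $j_l(z,\eta_*)$ be the list of derivatives of $\Theta$ in $\eta_*$ of order at most $l$. Let $W_l$ be the span of their differentials in $z$. Near a generic point of $H$, taken as the origin, the dimensions of $W_0,\dots,W_n$ are constant. If $W_l=W_{l+1}$, then $W_l$ is invariant under differentiation in $\eta_*$, so it does not depend on $\eta_*$. Since $\dim W_0=1$, this happens for some $l\le n-1$.

Put $m=\dim W_{n-1}$, and let $\pi$ consist of $m$ components of $j_{n-1}(z,0)$ with independent differentials. Then $\pi(z)=\pi(\tilde z)$ if and only if $Q_z=Q_{\tilde z}$. If this holds and $z\in H$, then $\rho(\tilde z,\bar z)=0$. By reality $\rho(z,\bar{\tilde z})=0$, and hence $\tilde z\in H$. So $H$ is a union of fibres of $\pi$, and it is Levi-flat if $m=1$. Define $\pi'$ in the same way. The identity $\bar f(Q_z)=Q'_{f(z)}$ gives $\pi'\circ f=g\circ\pi$.

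Let $m\ge2$. Replacing $H,H',f$ by $\pi(H),\pi'(H'),g$, we may assume that $m=n$ and $f=g$. At a generic point, $z'$ is then a Nash function of $\eta'_*$ and $j'_{m-1}(z',\eta'_*)$. Write $J^l$ for the $l$-jet. The chain rule, applied to $\bar g(Q_z)=Q'_{g(z)}$, gives a Nash mapping $\Psi$ such that
$$g(z)=\Psi\big(z,\eta,J^{m-1}\bar g(\eta)\big)\qquad\text{whenever }\rho(z,\eta)=0.\tag{4.1}$$

Apply to (4.1) the tangent fields $\partial_{z_j}-(\rho_{z_j}/\rho_{\eta_m})\partial_{\eta_m}$. This expresses $J^{m-1}g(z)$ as a Nash function of $z$, $\eta$ and $J^{2m-2}\bar g(\eta)$. Conjugating and fixing the other point at the origin, we find that $J^{m-1}\bar g$ is Nash on $Q_0$. By (4.1), $g(z)$ is then a Nash function on the manifold
$$\{(z,\eta):\eta\in Q_0,\ \rho(z,\eta)=0\}.$$
The projection of this manifold to $z$ has generic rank $m$. Otherwise the hypersurfaces $\{\rho(\cdot,\eta)=0\}$, $\eta\in Q_0$, would all coincide, giving $W_1=W_0$ and $m=1$. Composing with a Nash section of the projection, we see that $g$ is Nash.

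We have used a bounded number of differentiations, substitutions, linear sections and implicit functions. Each of these increases degrees by a bounded amount. ∎

Call a nonconstant Nash function $y$ *separated* for a branch $f$ if
$$y'\circ f=g\circ y\tag{4.2}$$
for some Nash function $y'$ on $V'$ and some nonconstant holomorphic function $g$ of one variable. If $g$ is algebraic, we can change $y'$ near a generic point so that $g$ becomes the identity. The property persists under continuation.

By Lemma 4.1, every component of $\pi$ at a matched face is separated. The corresponding function $g$ can be transcendental only when the face is Levi-flat.

*Proof of Theorem 1, assuming Theorem 3.* (a) Consider systems $x_1,\dots,x_r$ of separated functions with independent differentials, each of which is a continuation of a component of $\pi$ at some matched face. By Theorem 3 there is such a system with $r\ge1$. Take $r$ maximal.

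Suppose that $r<n$. The branch maps the fibres of $u=(x_1,\dots,x_r)$ into those of the Nash submersion $(x_1',\dots,x_r')$, so $u$ is admissible. Lemma 3.3 continues $u$ to a matched face $H$ transversal to its fibres. There $\ker d\pi\subset TH$, while $\ker du\not\subset TH$. So some component of $\pi$ is independent of $u$, which contradicts maximality. Thus $r=n$, and we have (2.1). By continuation it holds for every branch near a generic point.

(b) By symmetry it is enough to consider a face $H$ of $D$, and by Theorem 3 we may assume $n>1$. Shrink $U$ about a generic point of $H$, so that every determination of the algebraic mapping $x$ is a chart on $U$. Continue (2.1) to an open set $U_0\subset U^+$.

One family of coordinate lines, say the fibres of $u=(x_2,\dots,x_n)$, is transversal to $H$. Shrinking $U$ and choosing $U_0$ again, we may assume that each line through $U_0$ meets $H$ and has connected intersection with $U^+$. By (2.1), $u$ is admissible with $m=1$.

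The domain $D_c$ contains the whole of $u^{-1}(c)\cap U^+$. Hence the arc $u^{-1}(c)\cap H$ contains a face of $D_c$. By the case $n=1$ of Theorem 3, it contains a face matched in $\Gamma_c$. Lemma 3.2 finishes the proof. ∎

*Proof of Corollary 1.* All $g_i$ are the identity, so $f=(x')^{-1}\circ x$. Each $x_i$ is a component of some $\pi$, and $x_i'$ is the corresponding component of $g^{-1}\circ\pi'$. Their degrees are bounded by Lemma 4.1, and so is the degree of $f$.

If a proper self-mapping has $k$ sheets, its $j$-th iterate has $k^j$ sheets. This number is at most the degree of the iterate, which is bounded independently of $j$. Hence $k=1$. ∎

*Proof of Corollary 2.* By Corollary 1, the graph of a biholomorphism $D_a\to D_b$ is an irreducible component of $W\cap(D_a\times D_b)$, for an algebraic variety $W$ of uniformly bounded degree. It is therefore the closure in $D_a\times D_b$ of a connected component of the regular part of this set. All such sets belong to one semialgebraic family. Being the graph of a biholomorphism is a first-order condition, so the Tarski–Seidenberg theorem applies. ∎

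## 5. Proof of Theorem 2

The calculation in this section is a variant of the classical criterion for a web to be parallelizable. Related dichotomies between algebraicity and group laws appear in [ES] and [Hw].

We use the theorem of Weierstrass proved in [P]: *if a nonconstant holomorphic germ $\Psi$ satisfies an algebraic relation between $\Psi(t)$, $\Psi(\tilde t)$ and $\Psi(t+\tilde t)$, then $\Psi$ is an algebraic function of $t$, of some $e^{ct}$, or of some $\wp_\Lambda(t)$.*

Start from (2.1) on a polydisc, and let $I_0$ be the set of indices for which $g_i$ is the identity. Each remaining $g_i$ has a Zariski dense graph in $\mathbb C^2$. Hence we have the following principle.

$(**)$ *A Nash identity in $x$ and $(x_i')_{i\notin I_0}$ that holds on the graph of $f$ holds for independent values of these variables.*

Let $y$ be a separated function on an open part of the polydisc, with $y'$ and $g$ as in (4.2). Let $I(y)$ be the set of indices of the variables on which $y$ depends. The function $y'$ depends on the variables with the same indices.

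If $g$ is algebraic, then $(**)$ applied to (4.2) gives $I(y)\subset I_0$. If $I(y)$ contains some $j\in I_0$, then restricting (4.2) to a line in the direction $x_j$ shows that $g$ is algebraic. So either $I(y)\subset I_0$, or $I(y)$ is disjoint from $I_0$ and $g$ is transcendental.

Consider the second case, and suppose that $I(y)$ contains two indices $i\ne j$. We use subscripts on $y,y'$ for partial derivatives. Differentiating (4.2) gives
$$\frac{\dot g_i(x_i)}{\dot g_j(x_j)}=\frac{y_i}{y_j}(x)\,\frac{y_j'}{y_i'}(x').\tag{5.1}$$
Fixing all variables except $x_i$, we find $\dot g_i=A_i(x_i,g_i(x_i))$ with $A_i$ Nash, and similarly for $j$. Substitute these expressions in (5.1). By $(**)$ the resulting identity holds for independent $x$ and $x'$.

Now fix all variables except $x_i$ and $x_i'$. This gives $A_i=a_i(x_i)/a_i'(x_i')$ with Nash functions $a_i,a_i'$. So along the graph there is a common differential
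$$dt_i=a_i(x_i)\,dx_i=a_i'(x_i')\,dx_i'.\tag{5.2}$$
It is unique up to a constant factor. Indeed, the ratio of two such differentials is Nash both in $x_i$ and in $g_i(x_i)$, hence constant.

The identity (5.1) now reads
$$\frac{y_i/a_i}{y_j/a_j}(x)=\frac{y_i'/a_i'}{y_j'/a_j'}(x').$$
The variables on the two sides are independent, so both sides are constant. Therefore
$$y=\Psi(t),\qquad y'=\Psi'(t),\qquad t=\sum_{i\in I(y)}c_it_i,\quad c_i\ne0.\tag{5.3}$$

Normalize the $t_i$ to vanish at a generic point. Then $\Psi(c_it_i)$, $\Psi(c_jt_j)$ and $\Psi(c_it_i+c_jt_j)$ are Nash functions of $x_i$, of $x_j$, and of $(x_i,x_j)$ respectively. So $\Psi$ has an algebraic addition theorem, and so has $\Psi'$. By Weierstrass's theorem there are functions $E,E'$ of the required kind such that, for all $i\in I(y)$, the coordinate $x_i$ is algebraic in $E(c_it_i)$ and $x_i'$ is algebraic in $E'(c_it_i)$. Translation of $t_i$ does not affect this.

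Join two indices outside $I_0$ if they belong to a common set $I(y)$. Let $I_1,\dots,I_s$ be the connected components of the resulting graph.

One pair $E,E'$ serves for a whole block. Indeed, suppose that $x_i$ is algebraic both in $E(ct_i)$ and in $E_1(c_it_i)$, and that $x_j$ is algebraic in $E_1(c_jt_j)$. Then $E(ct)$ and $E_1(c_it)$ are algebraically dependent, so $x_j$ is algebraic in $E(cc_jt_j/c_i)$. The same holds with primes and with the same constants. After rescaling the $t_i$, replace $x_i$ and $x_i'$ by $E(t_i)$ and $E'(t_i)$. This proves (1) and (2).

Every face contains a matched face by Theorem 1(b), so it suffices to prove (3) for a matched face $H$. Continue its mapping $\pi$ back to the polydisc. If $m\ge2$, the components of $\pi$ are separated with algebraic $g$, so they depend only on the variables of $I_0$. If $m=1$, then $y=\pi$ depends on the variables of a single block. In both cases $H$ is a union of fibres of $\pi$, which gives the first assertion of (3).

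Suppose that this block is as in (2). Then (5.3) holds, trivially so if $I(y)$ has one element, and $H=\{t\in\gamma\}$ for a real-analytic arc $\gamma$. By (5.2) and (5.3), $dt=a(y)\,dy=a'(y')\,dy'$ with Nash functions $a,a'$. The arc $\Psi(\gamma)$ is real algebraic, so $\bar y=S(y)$ on it with $S$ Nash. Along $\gamma$ we have
$$d\bar t/dt=\bar a(S(y))\,\dot S(y)/a(y),$$
which is a Nash function of $y$. In the same way, using $H'$, it is a Nash function of $y'=g(y)$. Since $g$ is transcendental, $d\bar t/dt$ is constant, and $\gamma$ is a straight segment. ∎

## 6. Boundary values on a pseudoconvex face

This section contains the main estimate. It uses neither Theorem 3 nor its consequences.

Let $H$ be a pseudoconvex face. We take as chart $n$ linear functions $z=(z_1,\dots,z_n)$ on $\mathbb C^N$, so that $z$ is bounded and holomorphic on all of $\Gamma$. Let
$$Z(\theta,\zeta),\qquad \theta\in\Theta\subset\mathbb R^{2n-2},\quad \zeta=x+iy,\quad|\zeta|<3,$$
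be a real-analytic diffeomorphism into $U$ that is holomorphic in $\zeta$, with $Z\in H$ for $y=0$ and $Z\in U^+$ for $y>0$. Such a family of discs is obtained by complexifying one parameter of $H$ whose direction is not complex tangential.

**Lemma 6.1.** *For $(\theta,x)$ in a set of positive measure, the fibre of $\Gamma$ over $Z(\theta,x+iy)$ converges as $y\downarrow0$ to $\mu$ distinct points of $\partial D'\setminus\Sigma'$.*

*Proof.* Choose a linear mapping $\lambda$ that is finite from $V'$ onto $\mathbb C^n$. Put $A=\lambda(\partial D')$ and $S=\lambda(\Sigma')\subset A$, adding a point to $\Sigma'$ if it is empty. Let $\sigma=\operatorname{dist}(\cdot,S)$.

The mapping $b(z,w)=\lambda(w)$ from $\Gamma$ to $\mathbb C^n$ is bounded, has boundedly many sheets, and is proper over $\mathbb C^n\setminus A$. The symbols $\nabla$ and $dV$ refer to the Euclidean metric pulled back by $b$.

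Shrink $\Theta$ to a ball, and let $K=Z(\overline\Theta\times\{|\zeta|\le2\})$. On $K\cap U^+$ the quantities $y$ and $|\rho|$ are comparable.

*Step 1: a gradient estimate.* Split a vector $v$ into a part in $\ker\partial\rho$ and a normal part. Pseudoconvexity then gives, for the complex Hessian $\mathcal L$ on $U^+$,
$$\mathcal L\rho(v)\ge-C\big(|\rho||v|^2+|v||\partial\rho(v)|\big).$$
Hence $\tau=-\log(-\rho)$ satisfies the inequality that underlies [DF1]:
$$\mathcal L\tau(v)\ge\tfrac12|\partial\tau(v)|^2-C|v|^2.\tag{6.1}$$
Put $G=|\nabla\tau|+|\nabla z|$. We claim that for every Whitney cube $Q$ of $\mathbb C^n\setminus A$, of side $r$,
$$\int_{b^{-1}(Q)\ \text{over}\ K\cap U^+}G\,dV\le Cr^{2n-1}.\tag{6.2}$$

Let $\psi$ be a cutoff function equal to $1$ on $Q$, supported in $2Q\subset\mathbb C^n\setminus A$, with $|\nabla\psi|\le C/r$. Its pullback has compact support in $\Gamma$, of volume at most $Cr^{2n}$. The integrands below come from smooth forms, so Stokes' theorem on the analytic set $\Gamma$ permits integration by parts.

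Multiply the identity $\nabla^2|z|^2=c|\nabla z|^2$ by $\psi^2$ and integrate by parts. Since $z$ is bounded, this gives
$$\int\psi^2|\nabla z|^2\,dV\le C\int|\nabla\psi|^2\,dV\le Cr^{2n-2}.$$

Next let $\chi\in C_0^\infty(U)$ equal $1$ on $K$. Restricted to $U^+$ and extended by zero, it is a smooth function on $D$ with $|\nabla\chi|\le C|\nabla z|$. The trace of (6.1) is $\nabla^2\tau\ge c|\nabla\tau|^2-C|\nabla z|^2$. Multiply it by $(\chi\psi)^2$ and integrate by parts, as in Moser's logarithmic estimate. We get
$$\int(\chi\psi)^2|\nabla\tau|^2\,dV\le C\int\big(\psi^2|\nabla z|^2+|\nabla\psi|^2\big)\,dV\le Cr^{2n-2}.$$
The Cauchy–Schwarz inequality now gives (6.2).

*Step 2: counting cubes.* We use the following standard bound [YC, Chapter 5]. For $r\le s$, the part of a fixed semialgebraic set of dimension at most $e$ that lies in a ball of radius $s$ can be covered by $C(s/r)^e$ balls of radius $r$.

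Consider the Whitney cubes of side $r$ that meet $b(\Gamma)$. On each of them $\sigma\ge cr$, and $\sigma$ varies by a bounded factor. Those on which $\sigma$ is comparable to $s$ lie near $A$ and within $Cs^{2-2n}$ balls of radius $Cs$. So there are at most
$$Cs^{2-2n}(s/r)^{2n-1}=Csr^{1-2n}$$
of them. Summing over dyadic $s$, we obtain
$$\sum_{\text{side }Q=r}r^{2n-1}\sup_Q\sigma^{-1/2}\le C.\tag{6.3}$$

*Step 3: a holomorphic minorant.* Let $\xi(\theta,\zeta)$ be the holomorphic extension in $\zeta$ of the covector $\partial\rho(Z(\theta,x))$. We may assume that it is defined on the whole disc, by shrinking and rescaling. Then $\xi=\partial\rho(Z)+O(y)$.

Put $b_\nu=\lambda(w_\nu)$ and $J_\nu=\det db_\nu$, the derivatives being taken in $z$. For a constant vector $e$ and a large integer $M$ define, at the point $Z(\theta,\zeta)$,
$$k_\nu=\Delta^M\,\xi\cdot\operatorname{adj}(db_\nu)\,e,\qquad h_\nu=J_\nu k_\nu,\qquad h=\prod_\nu h_\nu .$$
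By $(*)$ and Cauchy's inequalities, $k_\nu$ and $h_\nu$ are $O(y^{-L})$ for some $L$. The symmetric expression $h$ is holomorphic in $\zeta$. Since $\operatorname{adj}(db_\nu)=J_\nu(db_\nu)^{-1}$, on the $\nu$-th sheet we have
$$|h_\nu|/y\le C|J_\nu|^2G.\tag{6.4}$$

For $0<\delta<1/2$ consider
$$I(\delta)=\int_\Theta\int_{-1}^1\int_\delta^{1/2}\sum_\nu|h_\nu|\,\sigma(b_\nu)^{-1/4}\,\frac{dy}{y}\,dx\,d\theta .$$
The set $b^{-1}(A)$ has measure zero, so we may divide this integral according to the Whitney cube containing $b_\nu$. Put $r_0=\delta^{2L+2}$.

By (6.4), (6.2) and (6.3), each dyadic size of cubes contributes at most $C$. So the cubes with $r\ge r_0$ contribute at most $C\log(1/\delta)$. For the smaller cubes we use $h_\nu=J_\nu k_\nu$, the Cauchy–Schwarz inequality and (6.3). Their contribution is at most
$$C\delta^{-L-1}\Big(\sum_{r<r_0}\ \sum_{\text{side }Q=r}r^{2n}\sup_Q\sigma^{-1/2}\Big)^{1/2}\le C\delta^{-L-1}r_0^{1/2}=C .$$
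Thus
$$I(\delta)\le C\log(1/\delta).\tag{6.5}$$

*Step 4: Jensen's inequality.* Let $\Pi=\{|\zeta|<1,\ y>0\}$. Choose $\theta_0$ and $\zeta_0\in\Pi$ at which $\xi$, $\Delta$ and all $J_\nu$ are nonzero. Then choose $e$ so that $h(\theta_0,\zeta_0)\ne0$. For $\theta$ in a small ball $\Theta_0\ni\theta_0$ and $0<y<y_0$, with $y_0$ small, we have $|h(\theta,\zeta_0+iy)|\ge c$.

Apply the sub-mean value inequality on $\Pi$, at the point $\zeta_0$, to $\log|h(\theta,\cdot+iy)|$. The circular arc contributes at most $C$, by the polynomial bound on $h$. Hence
$$\int_{-1}^1\log|h(\theta,x+iy)|\,d\omega(x)\ge-C,\tag{6.6}$$
where $\omega$ is harmonic measure. It has a bounded positive density on $(-1,1)$.

Let $m_\delta$ be the probability measure on $\Theta_0\times(-1,1)\times(\delta,y_0)$ proportional to $d\theta\,d\omega(x)\,dy/y$. Jensen's inequality and (6.5) give, for small $\delta$,
$$\frac1\mu\int\Big(\log|h|+\frac14\sum_\nu\log\frac1{\sigma(b_\nu)}\Big)dm_\delta\le\log\frac{C\,I(\delta)}{\log(y_0/\delta)}\le C .$$
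Together with (6.6), this yields
$$\int\sum_\nu\log\frac1{\sigma(b_\nu)}\,dm_\delta\le C.\tag{6.7}$$

For almost every $(\theta,x)\in\Theta_0\times(-1,1)$, the coefficients in (3.1) have limits as $y\downarrow0$, and the limit of $\Delta$ is nonzero. The $w_\nu$ then converge to $\mu$ distinct points of $\partial D'$. The integrand in (6.7) is bounded below, and its logarithmic means in $y$ converge to its limit at $y=0$, finite or infinite. By Fatou's lemma this limit is finite almost everywhere. So none of the limit points lies in $\Sigma'$. ∎

## 7. Proof of Theorem 3

We first treat strictly pseudoconvex faces. Once Lemma 6.1 is available, the argument adapts the classical proof of Hölder continuity; compare [FR], [BS].

**Lemma 7.1.** *Let $Y$ be a branched covering of degree at most $\mu$ of a ball $B(a,r)\subset\mathbb C^n$, and let $h$ be holomorphic on $Y$ with $|h|\le1$. On each connected component of the part of $Y$ over $B(a,\varepsilon r)$, the oscillation of $h$ is at most $C(n,\mu)\,\varepsilon^{1/\mu}$.*

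*Proof.* The coefficients of the characteristic polynomial of $h$ vary by $O(\varepsilon)$ over the smaller ball. So the values of $h$ there lie in at most $\mu$ discs of radius $O(\varepsilon^{1/\mu})$. A connected subset of their union has diameter $O(\varepsilon^{1/\mu})$. ∎

**Lemma 7.2.** *If a face $H$ of $D$ and all faces of $D'$ are strictly pseudoconvex, then $H$ contains a matched face.*

*Proof.* By Lemma 6.1, the fibres over a curve ending at some $p\in H$ converge to distinct points $q_1,\dots,q_\mu$ outside $\Sigma'$. Fix $q=q_\nu$. Let $H'\subset U'$ be the face through $q$, with the side $U'^+$ from which $q$ is approached. Take $\rho$ and $\rho'$ strictly plurisubharmonic.

There is a continuous negative plurisubharmonic function $\varphi$ on $D$ that equals $\rho$ in $U^+$ near $p$. Namely, take $\max(\rho-\varepsilon\chi,-\varepsilon/2)$ on $U^+$ and $-\varepsilon/2$ elsewhere, where the smooth function $\chi\ge0$ vanishes near $p$ and equals $1$ near $\partial U$.

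The maximum of $\varphi$ over the fibres of $\Gamma\to D'$ is negative and plurisubharmonic on $U'^+$. By the Hopf lemma,
$$|\rho'(w)|\le C|\rho(z)|\tag{7.1}$$
for all $(z,w)\in\Gamma\cap(U^+\times U'^+)$ near $(p,q)$.

Fix such a point $(z,w)$, and put $\delta=|\rho(z)|$. Let $Y_\varepsilon$ be the connected component through $(z,w)$ of the part of $\Gamma$ over $B(z,\varepsilon\delta)$. Apply Lemma 7.1 to the coordinates of $\mathbb C^{N'}$. For a small fixed $\varepsilon_1$, it shows that $Y_{\varepsilon_1}$ projects into $U'^+$.

Let $w^*\in H'$ be the point nearest to $w$, and let $h$ be the Levi polynomial of $\rho'$ at $w^*$. If $U'$ is small, then $\operatorname{Re}h\le-c|\cdot-w^*|^2$ on $U'^+$. Also $|h(w)|\le C\delta$ by (7.1). Apply Lemma 7.1 on $Y_{\varepsilon_1}$ to the function
$$\frac{h-h(w)}{h+\overline{h(w)}},$$
which is bounded by $1$ and vanishes at $w$. For a smaller fixed $\varepsilon_2$ we get $|h|\le3|h(w)|$ on $Y_{\varepsilon_2}$. So the projection of $Y_{\varepsilon_2}$ to $D'$ has diameter at most $C\delta^{1/2}$. Its projection to $D$ is the whole ball $B(z,\varepsilon_2\delta)$.

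Now let $z,\tilde z\in U^+$ lie within a small distance $r$ of one point of $H$. Join them by moving inward along the normal to depth $r$, then across, and then outward. This gives a chain of balls $B(z_i,\varepsilon_2|\rho(z_i)|)$, each containing the next centre, with $\sum|\rho(z_i)|^{1/2}\le Cr^{1/2}$. Apply the preceding estimate along the chain. For $(z,w)$ close enough to $(p,q)$ we obtain a point
$$(\tilde z,\tilde w)\in\Gamma\quad\text{with}\quad|\tilde w-w|\le Cr^{1/2}.\tag{7.2}$$

Let $(z,w)$ tend to $(p,q_\nu)$, for each $\nu$ in turn. Then (7.2) shows that every fibre over $U^+$ near $p$ has a point close to each $q_\nu$. So $\Gamma$ splits there into $\mu$ disjoint graphs. By (7.2) again, each of these branches is continuous up to $H$, and it maps $H$ into a face of $D'$.

For $n=1$ the branch extends across $H$ by the Schwarz reflection principle. For $n>1$ we use the theorem that a continuous $CR$ mapping between real-analytic strictly pseudoconvex hypersurfaces in $\mathbb C^n$ extends holomorphically ([PT]; see also [DP]). Lemma 3.1 completes the proof. ∎

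For degenerate faces we pass to the limit along complex leaves of the boundary, an idea that goes back to [RS]. By the *nullity* of a face we mean the dimension of the kernel of its Levi form.

**Lemma 7.3.** *Suppose that all faces of $D$ and $D'$ are pseudoconvex, and that their largest nullity $k$ is positive and is attained at a face $H$ of $D$. Then some branch has an admissible Nash submersion with fibres of dimension $k$.*

*Proof.* The Levi kernels of a face are tangent to a foliation by complex leaves [F]. We first check that these leaves are algebraic.

On the complexification $\{\rho(z,\eta)=0\}$ consider the Nash mapping $\kappa(z,\eta)=(\eta,[\rho_\eta(z,\eta)])$. The kernel of $d\kappa$ is the complexified Levi kernel, so it has constant dimension. Let $L$ be the leaf through $p$. The equation $\rho=0$ holds on the diagonal of $L\times\overline L$, and so does the condition that $T_zL$ lies in this kernel. Hence both hold on all of $L\times\overline L$. Therefore $L\times\{\bar p\}$ is the fibre of $\kappa$ through $(p,\bar p)$. This applies to the faces of both domains.

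Choose linear coordinates in which the leaves of $H$ are graphs over $t\in\mathbb C^k$. Parametrize $H\cap\{t=0\}$ algebraically by $s\in\mathbb R^{2(n-k)-1}$. The implicit function theorem, applied to $\kappa$, gives a Nash mapping $\Phi(s,t)$ of the complex variables $(s,t)$ with the following property. For real $s$ it parametrizes $H$, and $\Phi(s,\cdot)$ parametrizes a leaf. It is a submersion, and an immersion in $t$.

Write $s=(s_1,s')$, where $\partial\Phi/\partial s_1$ is not complex tangential. Choose the sign of $s_1$ so that $\Phi\in U^+$ when $\operatorname{Im}s_1>0$ and $s'$ is real. After rescaling, Lemma 6.1 applies with $\zeta=s_1$ and $\theta=(s',t)$.

For almost every real $s$, the coefficients in (3.1), composed with $\Phi(s_1+iy,s',\cdot)$, converge locally uniformly in $t$ as $y\downarrow0$. This follows from the theorems of Fatou and Vitali. By Lemma 6.1 and Fubini's theorem there is a set $\mathcal E$ of real $s$, of positive measure, with the following property. For $s\in\mathcal E$ and some $t_0$, the $\mu$ branches converge near $t_0$ to holomorphic mappings $F_\nu(t)$ with values in $\partial D'\setminus\Sigma'$.

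A holomorphic mapping into a pseudoconvex hypersurface is tangent to the Levi kernel. So each $F_\nu$ takes values in a leaf, which is algebraic of dimension at most $k$. Thus any $k+1$ components of $F_\nu$ satisfy a nontrivial polynomial equation. Passing to a subset of $\mathcal E$ of positive outer measure, we may assume that these equations all have degree at most a fixed $d$.

For a given choice of $k+1$ components $F_I$, the existence of such an equation means that the monomials $F_I^\alpha$, $|\alpha|\le d$, are linearly dependent. This is equivalent to the vanishing of all maximal minors of the matrix $(\partial_t^\beta F_I^\alpha)_{\alpha,\beta}$. Let $\mathcal W$ be one of these minors, regarded as a differential polynomial in $F$.

By $(*)$ and Cauchy's inequalities in $t$, for large $M$ the elementary symmetric functions of
$$(\Delta\circ\Phi)^M\,\mathcal W(w_\nu\circ\Phi),\qquad\nu=1,\dots,\mu,$$
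are bounded and holomorphic in $(s_1,t)$ for $\operatorname{Im}s_1>0$. They are real-analytic in $s'$. For $s\in\mathcal E$ their boundary values vanish near $t_0$, and hence for all $t$. By the boundary uniqueness theorem in $s_1$ and analyticity in $s'$, they vanish identically.

Choose $(s^0,t^0)$ with $\operatorname{Im}s_1^0>0$, with the other components of $s^0$ real, and with $\Phi(s^0,t^0)$ in $D^\circ\setminus\{\Delta=0\}$. Let $f$ be a branch near this point. All the minors $\mathcal W(f\circ\Phi)$ vanish for real $s'$, and so for all complex $s$ near $s^0$. Hence $f\circ\Phi(s,\cdot)$ takes values in an algebraic variety of dimension $k$ for all these $s$.

Finally, restrict $s$ to a complex affine subspace of dimension $n-k$ through $s^0$ for which $\Phi$ becomes a local biholomorphism. The $s$-component of the inverse mapping is the required submersion $u$. ∎

*Proof of Theorem 3.* For $n=1$ the theorem is Lemma 7.2. Let $n>1$, and assume the theorem in smaller dimensions. We may interchange $D$ and $D'$ whenever convenient.

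Suppose that some face is not pseudoconvex. By Levi's extension theorem the coefficients in (3.1) extend across it. The branches then extend across a point of the face where $\Delta\ne0$, and Lemma 3.1 applies.

Otherwise let $k$ be the largest nullity of a face of $D$ or $D'$. If $k=0$, Lemma 7.2 applies. If $1\le k\le n-1$, Lemma 7.3 gives an admissible submersion with fibres of dimension $k$. Lemma 3.3, which uses Theorem 3 only in dimension $k$, then gives a matched face. This proves Theorem 3, and with it Theorems 1 and 2. ∎
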